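\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathcal Q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{The Fourier dimension of fractal percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Fourier dimension, and the whole Fourier spectrum, of the fractal percolation set $E\subset\R^d$ for all values of the parameters. It was known that $E$ is a Salem set when its Hausdorff dimension is at most $2$. We show that $E$ is always a Salem set in $\R^3$, that this fails in every dimension $d\ge4$, and we find exactly when it holds. The loss of dimension is governed by auxiliary branching processes on the faces of the construction grid. The results extend to models with dependence between sibling cubes.
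\end{abstract}

\maketitle

\section{Introduction}

For a finite measure $\mu$ on $\R^d$, let $\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu(x)$. The \emph{Fourier dimension} $\dim_FA$ of a nonempty compact set $A\subset\R^d$ is the supremum of those $t\in[0,d]$ for which $A$ carries a probability measure with
\[
|\widehat\mu(\xi)|\le C|\xi|^{-t/2}\quad\text{for all }\xi\ne0 .
\]
It never exceeds the Hausdorff dimension $\dim_HA$, and $A$ is a \emph{Salem set} if the two are equal. Since the work of Salem \cite{Sal} and Kahane \cite{Kah}, random constructions have been the main source of Salem sets. See \cite{Mat} for background.

We compute the Fourier dimension of \emph{fractal percolation}. Fix integers $d\ge1$ and $M\ge2$, and let $M^{-d}<p<1$. Cut $[0,1]^d$ into $M^d$ congruent closed cubes and retain each independently with probability $p$. Repeat this independently inside every retained cube. If $E_n$ is the union of the cubes left after $n$ steps, the limit set is $E=\bigcap_nE_n$. Write
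\[
p=M^{-\kappa},\qquad s=d-\kappa .
\]
The event $E\neq\varnothing$, called \emph{non-extinction}, has positive probability, and almost surely on this event $\dim_HE=s$ (see \cite{LP}).

Shmerkin and Suomala \cite[Chapter 14]{SS} proved that $E$ is almost surely a Salem set on non-extinction if $s\le2$. They used the natural measure, the weak limit of $p^{-n}\mathbf 1_{E_n}\,dx$. This measure cannot give more, because its projections to the coordinate axes do not have continuous densities. The same threshold appears in the recent determination of the Fourier dimension of Mandelbrot cascades \cite{CHQW,CLS}: for the cascade measures in $\R^d$ studied in \cite{CLS}, it is the minimum of $2$ and the correlation dimension. These results concern particular measures. To our knowledge, the Fourier dimension of the \emph{set} $E$ has remained unknown for every $s>2$, and so has the question whether $E$ is then a Salem set.

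We prove the following.

\begin{theorem}\label{thm:dim}
Almost surely on non-extinction,
\[
\dim_FE=\min_{0\le j\le d}\ \max\{2j,\ d+j-2^j\kappa\}.
\]
\end{theorem}

The term $j=0$ equals $s$. In $\R^4$, for example, the formula reads
\[
\dim_FE=\begin{cases}
s,& 0<s\le2,\\
2,& 2\le s\le 5/2,\\
2s-3,& 5/2\le s\le3,\\
s,& 3\le s<4 .
\end{cases}
\]

\begin{theorem}\label{thm:salem}
If $d\le3$, then $E$ is a Salem set almost surely on non-extinction. Let $d\ge4$ and $m=\lfloor(d-1)/2\rfloor$. Then, almost surely on non-extinction, $E$ is a Salem set if and only if
\[
s\le2,\qquad\text{or}\qquad s\ge d-\frac{m}{2^m-1},\qquad\text{or}\qquad(d,s)=(5,4).
\]
\end{theorem}

Fraser \cite{Fra} introduced the \emph{Fourier spectrum} $\dim_F^\theta A$, $0\le\theta\le1$, which equals $\dim_FA$ at $\theta=0$ and $\dim_HA$ at $\theta=1$. We recall the definition in Section \ref{sec:prel}. Put
\[
\alpha_j(\theta)=2j+(d-j)\theta,\qquad\beta_j=d+j-2^j\kappa,
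\]
and
\begin{equation}\label{eq:Phi}
\Phi(\theta)=\min\Big\{s,\ \min_{1\le j\le d}\max\{\alpha_j(\theta),\beta_j\}\Big\}.
\end{equation}
This function is positive, continuous and nondecreasing. Theorem \ref{thm:dim} is the case $\theta=0$ of our third result.

\begin{theorem}\label{thm:spec}
Almost surely on non-extinction, $\dim_F^\theta E=\Phi(\theta)$ for all $\theta\in[0,1]$.
\end{theorem}

Section \ref{sec:prel} contains notation and standard tools. The three theorems are proved in Section \ref{sec:proofs} and extended to dependent selection rules in Section \ref{sec:gen}. Section \ref{sec:rem} lists some consequences and questions.

\section{Preliminaries}\label{sec:prel}

\subsection{Fourier decay and the Fourier spectrum}

The radii $R$ and $r$ range over $1,2,4,\dots$, and
\[
A_R=\{\xi: R\le|\xi|_\infty<2R\}
\]
in whichever Euclidean space is being considered. For $\theta\in[0,1]$, let $q=2/\theta\in[2,\infty]$ and let $q'\in[1,2]$ be the conjugate exponent. Note that
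\begin{equation}\label{eq:exp}
\frac dq+\frac j{q'}=\frac{\alpha_j(\theta)}2 .
\end{equation}
For a finite measure or an integrable function $\mu$ on $\R^d$, set
\[
N_\theta(\mu,R)=R^{-d/q}\|\widehat\mu\|_{L^q(A_R)} .
\]
We say that $\mu$ has \emph{decay $(\theta,t)$} if $\sup_RR^{t/2}N_\theta(\mu,R)<\infty$. This property is preserved by homotheties. The number $\dim_F^\theta A$ is the supremum of those $t\in[0,d]$ for which $A$ carries a probability measure with decay $(\theta,t)$. For $\theta>0$, the definition in \cite{Fra} asks instead that $\int|\widehat\mu(\xi)|^{2/\theta}|\xi|^{t/\theta-d}\,d\xi$ be finite. Splitting this integral over the sets $A_R$ shows that the suprema agree.

\begin{lemma}\label{lem:basic}
Let $\mu$ be a nonzero finite measure on $\R^d$ with compact support and with decay $(\theta,t)$, where $t>0$. Then
\begin{enumerate}
\item[(a)] $\mu$ has decay $(\theta',t)$ for all $\theta'\in[\theta,1]$;
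\item[(b)] $\dim_H\spt\mu\ge\min\{d,t\}$;
\item[(c)] $\mu$ has decay $(0,t-d\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is H\"older's inequality. By (a) with $\theta'=1$, the energy integral $\int|\widehat\mu|^2|\xi|^{a-d}\,d\xi$ is finite for $0<a<\min\{d,t\}$. This gives (b), see \cite[Chapters 2 and 3]{Mat}.

For (c), take $\chi\in C_c^\infty$ equal to $1$ on $\spt\mu$, so that $\widehat\mu(\xi)=\int\widehat\mu(\xi-\zeta)\widehat\chi(\zeta)\,d\zeta$. For large $\xi$, H\"older's inequality bounds the contribution of $|\zeta|\le|\xi|/2$ by $C|\xi|^{d/q-t/2}$. The rest decays faster than any power of $|\xi|$.
\end{proof}

For $2\le q<\infty$, the space $L^q$ has type $2$. Thus independent, centered, square integrable random elements $Z_i$ of $L^q$ satisfy
\begin{equation}\label{eq:type}
\EE\Big\|\sum_iZ_i\Big\|_q^2\le C_q\sum_i\EE\|Z_i\|_q^2 ,
\end{equation}
where $C_q$ depends only on $q$, see \cite[Section 9.2]{LT}.

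\subsection{Cubes and a zero-one law}

Let $\QQ_n$ be the family of all cubes $M^{-n}(z+[0,1]^d)$, $z\in\Z^d$. To every $Q\in\QQ_n$, $n\ge1$, we attach a Bernoulli variable $X_Q$ of mean $p$, all of them independent. A cube $Q\in\QQ_n$ contained in $[0,1]^d$ is \emph{alive} if $X_{Q'}=1$ for all $Q'\in\QQ_1\cup\dots\cup\QQ_n$ containing $Q$. Then $E_n$ is the union of the alive cubes of $\QQ_n$. Let $\mathcal F_n$ be the $\sigma$-algebra generated by the variables of the first $n$ levels.

\begin{lemma}\label{lem:01}
Fix $\theta$ and $t$. If with positive probability $E$ carries a probability measure with decay $(\theta,t)$, then this holds almost surely on non-extinction.
\end{lemma}

\begin{proof}
For fixed $C$, the compact subsets of $[0,1]^d$ carrying a probability measure with $N_\theta(\mu,R)\le CR^{-t/2}$ for all $R$ form a closed family in the Hausdorff metric. So the event is measurable. Let $u<1$ be the probability of its complement. Then $u\ge u_0:=\PP(E=\varnothing)$.

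Inside each retained cube of the first level, $E$ contains a homothetic image of an independent copy of $E$. Hence $u\le G(u)$, where $G$ is the generating function of the number of these cubes. The function $G$ is strictly convex and fixes $u_0$ and $1$, so $G(v)<v$ on $(u_0,1)$. It follows that $u=u_0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:dim}--\ref{thm:spec}}\label{sec:proofs}

\subsection{Outline of the method}

If a measure on $E$ has decay $(\theta,t)$ with $t>\alpha_j(\theta)$, then its slices by coordinate planes of codimension $j$ vary continuously with the plane. On an $M$-adic plane, the slice must therefore live on points which $E$ approaches from all $2^j$ sides. These points are controlled by a branching process with retention probability $p^{2^j}$, and this gives the upper bound. Auxiliary branching processes, and the traces of $E$ on $M$-adic hyperplanes, were used in \cite{CORS} to study exceptional points for porosity.

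For the lower bound we construct new measures on $E$. We replace the discontinuous factors $X_Q/p$ that define the natural measure by weights of mean one which are smooth across all faces of codimension less than a chosen integer $J$. Smoothness across a face of codimension $j$ is obtained by asking that all $2^j$ cubes around it be retained. The cost in second moments gives the exponents $\beta_j$, $j<J$, and the remaining singularities give $\alpha_J(\theta)$. Type inequalities were applied to the Fourier decay of cascades in \cite{CHQW}, and were combined with smooth localization for Gaussian multiplicative chaos in \cite{CLQ}. We use both of these devices.

\subsection{The upper bound}

Let $1\le j<d$ and write points of $\R^d$ as $(x,y)\in\R^j\times\R^{d-j}$. Call $x\in(0,1)^j$ \emph{$M$-adic} if $x\in M^{-m}\Z^j$ for some $m$. For $\omega\in\{-1,1\}^j$, let $E^{x,\omega}$ be the set of those $y$ for which $(x,y)$ belongs to the closure of
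\[
\{(x',y')\in E:\ \omega_i(x_i'-x_i)>0\text{ for }i=1,\dots,j\}.
\]
These sets are compact. Put $F_x=\bigcap_\omega E^{x,\omega}$.

\begin{lemma}\label{lem:faces}
Almost surely, for all $1\le j<d$ and all $M$-adic $x\in(0,1)^j$, either $F_x=\varnothing$ or $\dim_HF_x\le d-j-2^j\kappa$.
\end{lemma}

\begin{proof}
There are countably many pairs $(j,x)$, so we may fix one, with $x\in M^{-m}\Z^j$. Let $n>m$. Denote by $I_\omega\subset\R^j$ the cube of side $M^{-n}$ which has $x$ as a vertex and lies on the side $\omega$ of $x$.

If $y\in F_x$, then for every $\omega$ there is an alive cube $I_\omega\times D_\omega\in\QQ_n$ with $y\in D_\omega$. There are at most $CM^{n(d-j)}$ tuples $(D_\omega)_\omega$ of level $n$ cubes in $[0,1]^{d-j}$ with a common point. For distinct $\omega$, the cubes $I_\omega\times D_\omega$ have distinct ancestors at each of the levels $m,\dots,n$. Hence they are all alive with probability at most $p^{2^j(n-m)}$.

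So $F_x$ is covered by a family of cubes of side $M^{-n}$ whose expected cardinality is at most $C_xM^{n(d-j-2^j\kappa)}$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{proposition}\label{prop:upper}
Almost surely on non-extinction, $\dim_F^\theta E\le\Phi(\theta)$ for all $\theta\in[0,1]$.
\end{proposition}

\begin{proof}
Fix a realization with $\dim_HE=s$ for which the conclusion of Lemma \ref{lem:faces} holds. Let $\mu$ be a probability measure on $E$ with decay $(\theta,t)$, $t>0$. Since $s<d$, Lemma \ref{lem:basic}(b) gives $t\le s$. It remains to show that $t\le\beta_j$ whenever $j\ge1$ and $t>\alpha_j(\theta)$. For such $j$ we have $2j<t<d$.

Let $\Gamma(\eta)=\int_{\R^j}|\widehat\mu(\xi,\eta)|\,d\xi$ for $\eta\in\R^{d-j}$. If $\eta\in A_r$, then $(\xi,\eta)\in A_R$ for some $R\ge r$. We split the integral accordingly and apply H\"older's inequality, first in $\xi$ and then in $\eta$. This gives
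\begin{equation}\label{eq:Gamma}
\|\Gamma\|_{L^2(A_r)}\le Cr^{(d-j)(\frac12-\frac1q)}\sum_{R\ge r}R^{\frac j{q'}+\frac dq-\frac t2}\le Cr^{\frac{d-j}2-\frac{t-2j}2},
\end{equation}
where the series converges by \eqref{eq:exp}. In the same way, $\Gamma$ is square integrable on $\{|\eta|_\infty<1\}$.

For a Schwartz function $\psi$ on $\R^{d-j}$, the projection of $\psi(y)\,d\mu(x,y)$ to $\R^j$ has the Fourier transform $\xi\mapsto\int\widehat\mu(\xi,\eta)\widehat\psi(-\eta)\,d\eta$. By the bounds on $\Gamma$, this is integrable. The projection therefore has the continuous density
\[
x\mapsto\nu_x(\psi):=\iint\widehat\mu(\xi,\eta)\,\widehat\psi(-\eta)\,e^{2\pi ix\cdot\xi}\,d\xi\,d\eta .
\]
For every $x$, the functional $\nu_x$ is positive and depends only on the restriction of $\psi$ to $[0,1]^{d-j}$. So it is a finite measure on this cube, and the formula shows that $|\widehat{\nu_x}|\le\Gamma$ almost everywhere. By \eqref{eq:Gamma}, $\nu_x$ has decay $(1,t-2j)$ in $\R^{d-j}$.

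The total mass of $\nu_x$ is a continuous function of $x$, with integral $1$, which vanishes outside $[0,1]^j$. We can thus fix an $M$-adic $x\in(0,1)^j$ with $\nu_x\neq0$.

We claim that $\spt\nu_x\subset F_x$. Let $\psi\in C_c^\infty$ have support disjoint from $E^{x,\omega}$. By compactness, there is $\rho>0$ such that $E$ does not meet $U\times\spt\psi$, where
\[
U=\{x':0<\omega_i(x_i'-x_i)<\rho\text{ for all }i\}.
\]
The continuous density $x'\mapsto\nu_{x'}(\psi)$ then vanishes on $U$, and hence at $x$. This holds for each $\omega$, which proves the claim.

Lemma \ref{lem:basic}(b) in $\R^{d-j}$ and Lemma \ref{lem:faces} now give
\[
\min\{d-j,\ t-2j\}\le\dim_HF_x\le d-j-2^j\kappa .
\]
Since $\kappa>0$, this means that $t\le\beta_j$.
\end{proof}

\subsection{Smooth weights}\label{sub:weights}

Fix integers $1\le J\le d$ and $L\ge2$, and put
\[
\tau=\min_{0\le j<J}\beta_j .
\]
From now on, constants $C$ are deterministic. They may depend on the fixed parameters, including $L$, but not on the level $n$, the radius $R$ or the location.

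Let $S$ be the set of points of $\R^d$ with at least $J$ integer coordinates, and let $S_n=M^{-n}S$. These closed null sets increase with $n$, and $\dist(x,S_n)\le CM^{-n}$ for all $x$. Choose a smooth $\chi\colon\R\to[0,1]$ which equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. Let $\delta=M^{-2L}/d$. For $x\notin S$ and $I\subset\{1,\dots,d\}$, define
\begin{gather*}
\sigma_i(x)=\sin^2(\pi x_i),\qquad\sigma_I=\sum_{i\in I}\sigma_i,\qquad V=\sum_{|I|=J}\frac1{\sigma_I},\\
a_i=\chi(\sigma_iV/\delta),\qquad\psi_I=\prod_{i\in I}a_i\prod_{i\notin I}(1-a_i).
\end{gather*}
The functions $\psi_I$ form a smooth partition of unity on $\R^d\setminus S$.

\begin{lemma}\label{lem:psi}
Let $x\notin S$.
\begin{enumerate}
\item[(a)] If $\psi_I(x)>0$, then $|I|<J$ and $\dist(x_i,\Z)<M^{-L}$ for all $i\in I$.
\item[(b)] If $x_i\in\Z$ for some $i\notin I$, or $x_i\in\frac12+\Z$ for some $i\in I$, then $\psi_I$ vanishes in a neighbourhood of $x$.
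\item[(c)] $|\partial^\gamma\psi_I(x)|\le C_\gamma\dist(x,S)^{-|\gamma|}$ for every multi-index $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a_i(x)>0$, then $\sigma_iV<\delta$. Since $V\ge1/d$, we get $4\dist(x_i,\Z)^2\le\sigma_i<M^{-2L}$. If $a_i(x)>0$ for all $i$ in a set $I'$ of size $J$, then $1\le\sigma_{I'}V<J\delta\le1$, which is impossible. This proves (a), and also the second case of (b). The first case holds because $a_i=1$ near $x$ when $x_i\in\Z$.

For (c), note that $|\nabla\sigma_i|\le C\sigma_i^{1/2}$ and that all derivatives of $\sigma_i$ are bounded. Hence $|\partial^\gamma\sigma_I|\le C_\gamma\sigma_I^{1-|\gamma|/2}$ for $|I|=J$, and consequently $|\partial^\gamma V|\le C_\gamma V^{1+|\gamma|/2}$. On the support of $a_i$ we have $\sigma_i\le1/V$, so there $|\partial^\gamma\sigma_i|\le C_\gamma V^{-1+|\gamma|/2}$. The product and chain rules give $|\partial^\gamma a_i|\le C_\gamma V^{|\gamma|/2}$, and the same bound for $\psi_I$. Finally, $V\le C\dist(x,S)^{-2}$.
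\end{proof}

Suppose that neither case of Lemma \ref{lem:psi}(b) occurs. Let $\mathcal C_I(x)$ be the family of the $2^{|I|}$ unit cubes $\prod_iT_i\in\QQ_0$ such that
\begin{itemize}
\item for $i\notin I$, the interval $T_i$ contains $x_i$;
\item for $i\in I$, the integer nearest to $x_i$ is an endpoint of $T_i$.
\end{itemize}
Where it is defined, this family is locally constant in $x$ and includes every cube of $\QQ_0$ containing $x$. For $n\ge1$ and $x\notin S_n$, define
\begin{equation}\label{eq:w}
w_n(x)=\sum_I\psi_I(M^nx)\,Y_{n,I}(x),\qquad Y_{n,I}(x)=\prod_{Q\in\mathcal C_I(M^nx)}\frac{X_{M^{-n}Q}}p ,
\end{equation}
omitting the terms with $\psi_I(M^nx)=0$.

The random functions $w_1,w_2,\dots$ are independent and nonnegative, and $\EE w_n(x)=1$. If $Q\in\QQ_n$ and $X_Q=0$, then $w_n$ vanishes in the interior of $Q$. By Lemma \ref{lem:psi}(b) and (c), $w_n$ is smooth outside $S_n$ and satisfies the deterministic bounds
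\begin{equation}\label{eq:wder}
|\partial^\gamma w_n(x)|\le C_\gamma\dist(x,S_n)^{-|\gamma|},\qquad|\gamma|\ge0 .
\end{equation}

Next we estimate second moments. For $z\in\Z^d$, let $U_{n,z}=M^{-n}(z+(-1,1)^d)$ and
\[
m_{n,z}=\sup\Big\{\prod_{k=1}^n\EE\, w_k(x)^2:\ x\in U_{n,z}\cap(0,1)^d\setminus S_n\Big\},
\]
with the convention $\sup\varnothing=0$.

\begin{lemma}\label{lem:count}
Given $\varepsilon>0$, we can choose $L$ so that for all $n$,
\[
\sum_zm_{n,z}\le CM^{n(2d-\tau+\varepsilon)}.
\]
\end{lemma}

\begin{proof}
If $|I|=j<J$, then $\EE Y_{k,I}^2=M^{2^j\kappa}=M^{d+j-\beta_j}\le M^{d-\tau+j}$. Jensen's inequality in \eqref{eq:w} and Lemma \ref{lem:psi}(a) therefore give
\begin{equation}\label{eq:second}
\prod_{k=1}^n\EE\, w_k(x)^2\le M^{n(d-\tau)}\prod_{i=1}^dM^{b_n(x_i)},
\end{equation}
where $b_n(y)=\#\{1\le k\le n:\dist(M^ky,\Z)<M^{-L}\}$.

For a word $u\in\{0,\dots,M-1\}^n$, let
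\[
D(u)=\{l\in\{L,\dots,n\}:u_{l-L+1}=\dots=u_l\}.
\]
If $\dist(M^ky,\Z)<M^{-L}$, then the base $M$ digits of $y$ in positions $k+1,\dots,k+L$ are all equal. So $b_n(y)\le L+|D(u)|$ whenever the expansion of $y\in(0,1)$ starts with $u$.

A digit in a position of $D(u)$ repeats the preceding digit. Hence at most $M^{n-|D|}$ words have $D(u)=D$. Moreover, $D(u)$ is a union of at most $n/L$ intervals of integers, one for each maximal run of at least $L$ equal digits. It follows that
\[
\sum_uM^{|D(u)|}\le M^n\sum_{l\le2n/L}\binom{n+1}l\le CM^{n(1+\varepsilon/d)}
\]
if $L$ is large enough. Each half-open cube of level $n$ meets at most $2^d$ of the sets $U_{n,z}$. Summing \eqref{eq:second} now proves the lemma.
\end{proof}

\subsection{The lower bound}

Fix a nonnegative $\varphi\in C_c^\infty((0,1)^d)$ with integral $1$, and let
\[
f_n=\varphi\,w_1\cdots w_n,\qquad n\ge0 .
\]
For each continuous function $g$, the sequence $\int gf_n$ is an $L^1$-bounded martingale. Applying this to a countable dense family of functions on $[0,1]^d$ that includes the constant $1$, we see that $f_n\,dx$ almost surely converges weakly to a finite measure $\mu$. Since $f_n=0$ almost everywhere outside $E_n$, and the sets $E_n$ are closed and decreasing, $\spt\mu\subset E$.

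\begin{lemma}\label{lem:incr}
Let $0<\theta\le1$ and $K=d+1$, and let $\varepsilon$ and $L$ be as in Lemma \ref{lem:count}. For all $n\ge1$ and all $R$,
\begin{align}
\EE\Big|\int(f_n-f_{n-1})\Big|^2&\le Cn^{2K}M^{-n(\tau-\varepsilon)},\label{eq:mass}\\
\EE\,N_\theta(f_n-f_{n-1},R)^2&\le Cn^{2K}M^{-n(\tau-\varepsilon)}\min\{1,M^n/R\}^{\alpha_J(\theta)}.\label{eq:incr}
\end{align}
\end{lemma}

\begin{proof}
Choose $\zeta\in C_c^\infty((-1,1)^d)$ whose integer translates sum to $1$. Then $f_n-f_{n-1}=\sum_zg_z$, where
\[
g_z(x)=\zeta(M^nx-z)\,\varphi(x)\,w_1(x)\cdots w_{n-1}(x)\,(w_n(x)-1).
\]
Given $\mathcal F_{n-1}$, the function $g_z$ is centered and depends only on the variables of the level $n$ cubes contained in $M^{-n}(z+[-2,2]^d)$. The functions $g_z$ with $z$ in a fixed class modulo $4\Z^d$ are thus conditionally independent. Applying \eqref{eq:type} conditionally to each class, we obtain
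\begin{equation}\label{eq:split}
\EE\,N_\theta(f_n-f_{n-1},R)^2\le C\sum_z\EE\,N_\theta(g_z,R)^2 .
\end{equation}
Similarly, the left side of \eqref{eq:mass} is at most $C\sum_z\EE\|g_z\|_1^2$.

Write $\|\cdot\|_\Omega$ for the norm of $L^2(\PP)$, and put $B_z=n^Km_{n,z}^{1/2}$. We claim that
\begin{equation}\label{eq:gder}
\|\partial_i^lg_z(x)\|_\Omega\le CB_z\dist(x,S_n)^{-l}\,\mathbf 1_{U_{n,z}}(x)
\end{equation}
for $x\notin S_n$, $1\le i\le d$ and $0\le l\le K$. Indeed, the product rule gives at most $(n+2)^l$ terms, and in each at most $l$ factors are differentiated. A factor differentiated $e$ times is bounded by $C\dist(x,S_n)^{-e}$. For the weights this follows from \eqref{eq:wder} and $S_k\subset S_n$, and for the two cutoffs from $\dist(x,S_n)\le CM^{-n}$. The cutoffs and $w_n-1$ are themselves bounded. What remains is a product of some of the independent variables $w_k(x)$. Since $\EE w_k(x)^2\ge1$ for every $k$, its second moment is at most $m_{n,z}$ for $x\in U_{n,z}\cap(0,1)^d$. Outside this set all terms vanish, and \eqref{eq:gder} follows.

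The case $l=0$ and Minkowski's integral inequality give
\begin{equation}\label{eq:L1}
\EE\|g_z\|_1^2\le CB_z^2M^{-2nd}.
\end{equation}
With Lemma \ref{lem:count}, this proves \eqref{eq:mass}. Since $N_\theta(g_z,R)\le C\|g_z\|_1$, it also proves \eqref{eq:incr} when $R\le M^n$.

Now let $R>M^n$ and $h=1/(4R)$. Let $\Delta_ig(x)=g(x+he_i)-g(x)$. Each $\xi\in A_R$ has a coordinate with $\frac14\le h|\xi_i|\le\frac12$, and then $|e^{2\pi ih\xi_i}-1|\ge1$. By the Hausdorff--Young inequality,
\begin{equation}\label{eq:HY}
\|\widehat{g_z}\|_{L^q(A_R)}\le\sum_{i=1}^d\|\Delta_i^Kg_z\|_{q'} .
\end{equation}
If $\dist(x,S_n)>2Kh$, we use
\[
\Delta_i^Kg_z(x)=h^K\int_{[0,1]^K}\partial_i^Kg_z\big(x+(v_1+\dots+v_K)he_i\big)\,dv
\]
and \eqref{eq:gder} with $l=K$. Otherwise we expand the difference and use \eqref{eq:gder} with $l=0$. In both cases, for almost every $x$,
\[
\|\Delta_i^Kg_z(x)\|_\Omega\le CB_z\min\Big\{1,\frac h{\dist(x,S_n)}\Big\}^K\mathbf 1_{U}(x),
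\]
where $U$ is the cube $M^{-n}(z+[-K-1,K+1]^d)$.

The points of $U$ within distance $\rho$ of $S_n$ have measure at most $CM^{-nd}(M^n\rho)^J$. Since $Kq'>J$, summing over $\rho=h,2h,4h,\dots$ gives
\[
\int_U\min\Big\{1,\frac h{\dist(x,S_n)}\Big\}^{Kq'}dx\le CM^{-nd}(M^n/R)^J .
\]
As $q'\le2$, Minkowski's integral inequality yields
\[
\big\|\,\|\Delta_i^Kg_z\|_{q'}\big\|_\Omega\le\Big(\int\|\Delta_i^Kg_z(x)\|_\Omega^{q'}\,dx\Big)^{1/q'}\le CB_zM^{-nd/q'}(M^n/R)^{J/q'} .
\]
We insert this in \eqref{eq:HY}, multiply by $R^{-d/q}$ and use \eqref{eq:exp}. The result is
\[
\EE\,N_\theta(g_z,R)^2\le CB_z^2M^{-2nd}(M^n/R)^{\alpha_J(\theta)} .
\]
Now \eqref{eq:incr} follows from \eqref{eq:split} and Lemma \ref{lem:count}.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $0<\theta\le1$ and $0<t<\Phi(\theta)$. Almost surely on non-extinction, $E$ carries a probability measure with decay $(\theta,t)$.
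\end{proposition}

\begin{proof}
Let $J\ge1$ be the least integer with $\alpha_J(\theta)\ge\Phi(\theta)$. Since $\alpha_d(\theta)=2d$, we have $J\le d$. For $1\le j<J$, definition \eqref{eq:Phi} forces $\beta_j\ge\Phi(\theta)$. Also $\beta_0=s\ge\Phi(\theta)$. Thus $\tau\ge\Phi(\theta)$.

Choose $t<t'<\Phi(\theta)$ and $\varepsilon=(\Phi(\theta)-t')/2$, so that $\tau-\varepsilon\ge t'+\varepsilon$. Construct $\mu$ with this $J$ and with $L$ given by Lemma \ref{lem:count}. By \eqref{eq:mass}, the martingale $\int f_n$ converges in $L^2$. Hence $\EE\mu(\R^d)=1$, and $\mu\neq0$ with positive probability.

Since $\alpha_J(\theta)\ge t'$, we have $\min\{1,M^n/R\}^{\alpha_J(\theta)}\le(M^n/R)^{t'}$. So \eqref{eq:incr} gives
\[
\EE\,N_\theta(f_n-f_{n-1},R)\le Cn^KM^{-n\varepsilon/2}R^{-t'/2}.
\]
Almost surely $\widehat{f_n}\to\widehat\mu$ pointwise, and $\widehat{f_0}=\widehat\varphi$ decays rapidly. Fatou's lemma and summation over $n$ give $\EE N_\theta(\mu,R)\le CR^{-t'/2}$. Therefore $\sum_RR^{t/2}N_\theta(\mu,R)$ has finite expectation, and $\mu$ almost surely has decay $(\theta,t)$. We normalize $\mu$ on the event $\mu\neq0$ and apply Lemma \ref{lem:01}.
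\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:dim} and \ref{thm:spec}]
The upper bound is Proposition \ref{prop:upper}. Almost surely on non-extinction, the conclusion of Proposition \ref{prop:lower} holds for all admissible rational pairs $(\theta,t)$ at once. By Lemma \ref{lem:basic}(a) and the continuity of $\Phi$, we get $\dim_F^\theta E\ge\Phi(\theta)$ for every $\theta\in(0,1]$. By Lemma \ref{lem:basic}(c), $\dim_FE\ge\Phi(\theta)-d\theta$ for all rational $\theta\in(0,1]$. Letting $\theta\to0$ gives $\dim_FE\ge\Phi(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:salem}]
By Theorem \ref{thm:dim}, $E$ is a Salem set exactly when $\beta_j\ge s$ for all integers $1\le j<s/2$, that is, when
\begin{equation}\label{eq:salem}
\kappa\le\frac j{2^j-1}\quad\text{for all integers }1\le j<s/2 .
\end{equation}
The right side equals $1$ at $j=1$ and is strictly decreasing in $j$. If $s\le2$, there is nothing to check. Let $s>2$, so that $d\ge3$.

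If $\kappa>1$, then \eqref{eq:salem} fails. If $\kappa<1$, then $d-1<s<d$, and the largest relevant $j$ is $m=\lfloor(d-1)/2\rfloor$. So \eqref{eq:salem} means that $\kappa\le m/(2^m-1)$, which always holds for $d=3$. If $\kappa=1$, then \eqref{eq:salem} holds exactly when $s\le4$, that is, for $(d,s)=(4,3)$ and $(5,4)$. The first of these pairs satisfies $\kappa\le m/(2^m-1)$.
\end{proof}

\section{Generalizations}\label{sec:gen}

Independence between siblings is not essential. Let $\mathcal X$ be a random subfamily of the $M^d$ first level subcubes of $[0,1]^d$. Suppose that
\begin{itemize}
\item each subcube belongs to $\mathcal X$ with the same probability $p\in(M^{-d},1)$;
\item with some probability $c>0$, all subcubes belong to $\mathcal X$.
\end{itemize}
Let every cube of $\bigcup_{n\ge0}\QQ_n$ select its children according to an independent copy of $\mathcal X$. Write $X_Q=1$ if $Q$ is selected by its parent and $X_Q=0$ otherwise, and define $E_n$ and $E$ as before. Again $\dim_HE=s$ almost surely on non-extinction \cite{LP}.

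\begin{theorem}
Theorems \ref{thm:dim}--\ref{thm:spec} hold for this random set.
\end{theorem}

\begin{proof}
The proof of Lemma \ref{lem:01} is unchanged. In Lemma \ref{lem:faces}, the ancestors at levels $m+1,\dots,n$ all have distinct parents, so their variables are still independent. The upper bound follows.

For the lower bound, replace $Y_{n,I}(x)$ in \eqref{eq:w} by the product of the same variables $X_{M^{-n}Q}$ divided by the expectation of this product. The expectation is at least $c^{2^d}$, so the properties of $w_n$ listed after \eqref{eq:w} remain valid.

To recover Lemma \ref{lem:count}, call a level $k$ \emph{exceptional} for $y\in\R$ if $M^ky$ is at distance less than $M^{-L}$ from an integer not divisible by $M$. In that case, for $k<k'<k+L$, the number $M^{k'}y$ is at distance less than $1/2$ from a multiple of $M$. So the exceptional levels for $y$ are at least $L$ apart.

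Suppose that $k$ is exceptional for no coordinate of $x$ and that $\psi_I(M^kx)>0$. Then any two of the cubes defining $Y_{k,I}(x)$ are separated by a grid hyperplane of level $k-1$. They have distinct parents, and $\EE Y_{k,I}(x)^2=p^{-2^{|I|}}$ as before. At the remaining levels we use $\EE Y_{k,I}(x)^2\le c^{-2^d}$. Thus \eqref{eq:second} holds with the extra factor $c^{-2^dd(n/L+1)}$, which is at most $CM^{n\varepsilon/2}$ for large $L$. Running the rest of the proof with $\varepsilon/2$ gives Lemma \ref{lem:count}.

Finally, in Lemma \ref{lem:incr} we split the indices $z$ into classes modulo $(2M+4)\Z^d$. Distinct functions $g_z$ in one class then involve children of distinct parents, and are conditionally independent. Nothing else changes.
\end{proof}

\section{Further remarks}\label{sec:rem}

\emph{a)} Let $J_0$ be the least $j\ge1$ with $2^j\kappa\ge d-j$. This is the first codimension in which the branching process on a face, whose mean offspring number is $M^{d-j}p^{2^j}$, dies out. Since $j\mapsto\beta_j$ is concave, Theorem \ref{thm:dim} can be written as
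\[
\dim_FE=\min\{s,\ \beta_{J_0-1},\ 2J_0\},
\]
and here $\beta_{J_0-1}>2J_0-2$. For fixed $M$ and $p$, it follows that $\dim_FE=2\log_2d+O(1)$ as $d\to\infty$, although $\dim_HE=d-O(1)$.

\emph{b)} Consider a nondegenerate Mandelbrot cascade with independent, identically distributed weights which vanish with probability $1-p>0$. Its closed support is a fractal percolation set, so Theorem \ref{thm:dim} gives the Fourier dimension of this support. This dimension exceeds $2$ if and only if $s>\max\{2,(d+1)/2\}$.

\emph{c)} We have not determined whether the supremum defining $\dim_FE$ is attained. Nor does the construction cover inhomogeneous fractal percolation. There the cost of smoothing across a face depends on the position of the face, and it would be interesting to find the formula that replaces \eqref{eq:Phi}.

\end{document}
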